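\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{How many disjoint cliques does a complete graph drawing contain?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Suppose that $n$ points in the plane are pairwise joined by curves, and that two curves without a common endpoint cross at most once. Weinberger and Zeng showed that the number of pairwise disjoint curves in such a drawing tends to infinity with $n$. We prove that it grows linearly. More generally, for every $2\le m\le n$, the drawing contains $n/m^{O(1)}$ complete sub-drawings on $m$ vertices, no two of which have a point in common. For fixed $m$ this is optimal up to a constant factor. Even for simple drawings, where curves with a common endpoint may not cross at all, the best published lower bound on the number of pairwise disjoint curves is of order $\sqrt n$. The proof combines Brouwer's fixed point theorem with a descent through nested regions of the drawing.
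\end{abstract}

\section{Introduction}\label{sec:introduction}

A \emph{complete graph drawing} consists of finitely many points in the plane, its vertices, and one curve between every two of them, its edges. We adopt the usual conventions. An edge is a simple piecewise smooth curve with no vertex in its interior. Two edges have finitely many common points, and each of these is a shared endpoint or a proper crossing. Edges with a shared endpoint are \emph{adjacent}. Following Weinberger and Zeng~\cite{WZ}, we call a drawing \emph{adjacent-simple} if adjacent edges never cross, and \emph{separate-simple} if no two non-adjacent edges cross more than once. A drawing with both properties is \emph{simple}. Thus, in a separate-simple drawing, the edges at a vertex may cross one another arbitrarily often.

For a set $A$ of $m\ge2$ vertices, let $K_A$ be the union of the edges with both endpoints in $A$. We call this subset of the plane an \emph{$m$-clique}. Two cliques are disjoint precisely when they share no vertex and no edge of one crosses an edge of the other. Our main result says that separate-simplicity alone lets us cover a constant fraction of the vertices by disjoint cliques of any fixed size.

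\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all integers $n\ge m\ge2$, every separate-simple complete graph drawing on $n$ vertices contains at least $n/m^{C}$ pairwise disjoint $m$-cliques.
\end{theorem}

No drawing has more than $n/m$ disjoint $m$-cliques, so the dependence on $n$ is best possible. The hypothesis cannot be weakened to allow two crossings between non-adjacent edges, since there may then be no disjoint edges at all~\cite{PT,WZ}.

The case $m=2$ has a long history for simple drawings. A drawing without crossings is called \emph{plane}. Rafla~\cite{Rafla} conjectured that simple complete graph drawings on $n\ge3$ vertices always have plane Hamiltonian cycles, which would give $\lfloor n/2\rfloor$ disjoint edges. Pach, Solymosi, and T\'oth~\cite{PST} found $\Omega(\log^{1/6}n)$ disjoint edges. This was raised to $\Omega(\log n/\log\log n)$ by Pach and T\'oth~\cite{PT}, to $\Omega(\log^{1+\varepsilon}n)$ by Fox and Sudakov~\cite{FS}, to $\Omega(n^{1/3})$ by Suk~\cite{Suk} (see also~\cite{Fulek,FR}), to $\Omega(n^{1/2-\varepsilon})$ by Ruiz-Vargas~\cite{RV}, and to $\Omega(\sqrt n)$ by Aichholzer, Garc\'ia, Tejel, Vogtenhuber, and Weinberger~\cite{AGTVW}. The last is the best published bound that we know of. For fixed $m\ge3$, the unavoidable patterns of Suk and Zeng~\cite{SZ} give $(\log n)^{1/4-o(1)}$ disjoint $m$-cliques in a simple drawing. The related problem of finding disjoint faces is treated in~\cite{HS,Zeng}. All of these results assume that adjacent edges do not cross. Weinberger and Zeng~\cite{WZ} discovered that either half of simplicity forces an unbounded number of disjoint edges. In the separate-simple case, their proof applies Ramsey's theorem to $43$-tuples of vertices, so the bound it gives is a many times iterated logarithm.

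A graph is a \emph{plane structure guaranteed} in a class of drawings if every sufficiently large drawing in the class has a plane sub-drawing of that graph. In separate-simple complete graph drawings, these structures are the graphs of maximum degree at most one~\cite[Theorem~3]{WZ}. Theorem~\ref{thm:main} determines, up to a constant factor, how large a drawing must be before they appear.

\begin{corollary}\label{cor:separate}
Every separate-simple complete graph drawing on $n$ vertices contains $\Omega(n)$ pairwise disjoint edges. Hence every $N$-vertex plane structure guaranteed in these drawings is forced by $O(N)$ vertices.
\end{corollary}

Simple drawings guarantee many more structures, namely the graphs that have both a one-stack and a one-queue layout; see~\cite[Section~5]{WZ}. All cycles and all trees are examples. Cliques of larger size give a linear bound whenever the components are bounded.

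\begin{corollary}\label{cor:simple}
For every $k$ there is a constant $C_k$ with the following property. Let $G$ be an $N$-vertex plane structure guaranteed in simple complete graph drawings, and suppose that each component of $G$ has at most $k$ vertices. Then every simple complete graph drawing on at least $C_kN$ vertices contains a plane sub-drawing of $G$.
\end{corollary}

The proof of Theorem~\ref{thm:main} works with weighted families of cliques. Its geometric part, in Sections~\ref{sec:deep} and~\ref{sec:light}, shows roughly that if the members of a family meet $\Delta$ other members on average, then some clique of the drawing meets at most $\Delta/4$ of them. This lets a greedy process add cliques while keeping intersections under control. The process might, however, use the same few vertices again and again. In Section~\ref{sec:main} we give each vertex a time before which it may not be used, and choose these times by Brouwer's theorem so that almost all vertices are used equally. Fixed point methods for finding disjoint objects go back at least to Aharoni and Haxell~\cite{AH}.

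From now on, drawings are complete and separate-simple unless stated otherwise. After a small perturbation that preserves the number of crossings of each pair of edges, we may assume that edges are polygonal and that every crossing lies on exactly two edges.

\section{The deep cells}\label{sec:deep}

This section studies cliques that surround a part of the drawing. A \emph{cell} of a closed subset of the plane is a connected component of its complement. A triangle of the drawing is a closed curve, possibly with self-crossings. A point not on it is \emph{inside} the triangle if the winding number around that point is odd. Thus a curve crosses a triangle an odd number of times exactly when one of its ends is inside and the other is not. This parity principle also underlies~\cite[Lemma~8]{WZ}.

Let $X$ be a set of at least three vertices. A point not on $K_X$ is \emph{deep for $X$} if it is inside every triangle of $X$, and \emph{shallow for $X$} if it is inside none. Both properties depend only on the cell of $K_X$ containing the point, and both pass to subsets of $X$. The unbounded cell is shallow. In simple drawings, a deep cell and a shallow cell form an antipodal pair in the sense of~\cite{AGTVW}.

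\begin{lemma}\label{lem:noreturn}
Let $|X|\ge5$, and let $e$ be an edge with no endpoint in $X$. If both endpoints of $e$ are deep for $X$, then $e$ avoids the closure of every shallow cell of $K_X$. The same holds with ``deep'' and ``shallow'' exchanged.
\end{lemma}

\begin{proof}
The edge $e$ meets $K_X$ only in proper crossings with single edges. So if $e$ meets the closure of a cell, it contains a point of that cell. Suppose that this happens for a cell of the type opposite to the endpoints of $e$. Such a point cuts $e$ into two parts, each of which crosses every triangle of $X$ an odd number of times. Since $e$ crosses a triangle at most three times, each part crosses every triangle exactly once.

Now fix one of the parts and five vertices of $X$. Summed over the ten triangles on these vertices, the number of crossings is ten. But each edge lies in three of the triangles, so the sum is divisible by three, a contradiction.
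\end{proof}

Call a set of $20$ vertices \emph{nested} if one of its vertices is deep for the other $19$.

\begin{lemma}\label{lem:nested}
There is an absolute constant $r_0$ with the following property. If $|U|=r_0$ and an edge $g$ with no endpoint in $U$ crosses every edge of $K_U$, then $U$ has a nested subset.
\end{lemma}

\begin{proof}
The edge $g$ crosses every triangle of $U$ three times, so exactly one endpoint of $g$ is inside it. Color each triple of $U$ by this endpoint. Fix an ordering of $U$. Color each quadruple by recording whether its first vertex is inside the triangle of the other three, and whether its last vertex is. If $r_0$ is large enough, Ramsey's theorem~\cite{Ramsey} gives vertices $u_1<\dots<u_{20}$ on which both colorings are constant. If either recorded answer is yes, then $u_1$ or $u_{20}$ is deep for the remaining vertices, as required.

Suppose that both answers are no, and put $X_1=\{u_1,\dots,u_5\}$ and $X_2=\{u_6,\dots,u_{10}\}$. The vertices of each of these sets are shallow for the other set, while one endpoint $p$ of $g$ is deep for both. Let $D_i$ be the cell of $K_{X_i}$ containing $p$. By Lemma~\ref{lem:noreturn}, $K_{X_2}$ avoids the connected set $\overline{D_1}$, so $\overline{D_1}\subseteq D_2$. By symmetry, $\overline{D_2}\subseteq D_1$. Then the nonempty bounded set $D_1$ is both open and closed, which is impossible.
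\end{proof}

\begin{lemma}\label{lem:dichotomy}
For every $m\ge2$ there is an integer $R\ge m$, bounded by a polynomial in $m$, with the following property. Given at most four edges and a set $Y$ of $R$ vertices containing none of their endpoints, at least one of the following holds.
\begin{enumerate}
\item[(a)] Some $m$-set $A\subseteq Y$ spans a clique $K_A$ that avoids the given edges.
\item[(b)] There are disjoint sets $X,Z\subseteq Y$ with $|X|=19$ and $|Z|\ge700m$ such that every vertex of $Z$ is deep for $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_1$ be the four-color Ramsey number for a complete graph on $r_0$ vertices. Put $r=m^{r_1}$ and $R=19+14000\,m\,r^{20}$, and suppose that (a) fails. Since $r\ge\binom{m+r_1-2}{r_1-1}$, the Erd\H{o}s--Szekeres bound for Ramsey numbers~\cite{ES} shows that every $r$-subset of $Y$ contains $r_1$ vertices all of whose connecting edges cross a given edge. Among these are $r_0$ vertices all of whose connecting edges cross the same given edge. By Lemma~\ref{lem:nested}, every $r$-subset of $Y$ has a nested subset.

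By double counting, $Y$ has at least $\binom R{20}/\binom r{20}$ nested subsets. Write each of them as $X\cup\{z\}$ with $z$ deep for $X$. Some $X$ occurs with at least
\[
\frac{\binom R{20}}{\binom r{20}\binom R{19}}=\frac{R-19}{20\binom r{20}}\ge700m
\]
different vertices $z$, which gives (b).
\end{proof}

\section{The light clique}\label{sec:light}

Fix $m\ge2$. A \emph{weighting} $x$ assigns a nonnegative real number $x(A)$ to every $m$-set $A$ of vertices. We write $x(\mathcal F)$ for the total weight of a family $\mathcal F$ of $m$-sets. The \emph{load} of a vertex is the total weight of the sets containing it. For a subset $P$ of the plane, put
\[
w(P)=\sum_{A:\;K_A\cap P\ne\emptyset}x(A).
\]
This function is monotone and subadditive in $P$. We say that $x$ is \emph{$\Delta$-sparse} if every load is at most $1$ and every family $\mathcal F$ satisfies
\begin{equation}\label{eq:sparse}
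\sum_{\substack{A,B\in\mathcal F\\ K_A\cap K_B\ne\emptyset}}x(A)\,x(B)\le\Delta\,x(\mathcal F).
\end{equation}
The sum runs over ordered pairs and includes those with $A=B$. The goal of this section is the following statement.

\begin{proposition}\label{prop:light}
There is an absolute constant $C_0$ such that the following holds for $m\ge2$ and $\Delta\ge m^{C_0}$. For every $\Delta$-sparse weighting of a separate-simple complete graph drawing on at least $m$ vertices, some $m$-set $A$ satisfies $w(K_A)\le\Delta/4$.
\end{proposition}

Let $R$ be given by Lemma~\ref{lem:dichotomy}, and choose $C_0$ so that $m^{C_0}\ge10^7Rm^8$ for all $m\ge2$. For the rest of the section, we fix a counterexample to the proposition and put
\[
\theta=\frac{\Delta}{100m^2}\ge10^5Rm^6 .
\]
Call an edge $e$ \emph{heavy} if $w(e)>25\theta$. Each $m$-clique $K_A$ has fewer than $m^2$ edges and satisfies $w(K_A)>\Delta/4=25\theta m^2$. Therefore
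\begin{equation}\label{eq:heavy}
\text{any $m$ vertices span a heavy edge.}
\end{equation}

We will descend into smaller and smaller regions bounded by pieces of edges, a device familiar from the search for empty triangles in simple drawings~\cite{FR}. An \emph{arc} is a closed piece of an edge whose ends are vertices or crossings. It may be a single point. Each arc comes with an edge containing it, its \emph{host}. A \emph{pocket} is a closed curve $\gamma$ made of an arc $\sigma$ followed by a concatenation $\pi$ of at most three arcs, such that
\[
w(\sigma)\ge2w(\pi)+\theta .
\]
A pocket may intersect itself. Its \emph{region} $\Omega(\gamma)$ is the union of $\gamma$ and its bounded cells, which is a compact connected set. There are only finitely many pockets.

The endpoints of the at most four hosts of $\gamma$ are called \emph{forbidden}. There are at most eight forbidden vertices, so the $m$-sets containing one have total weight at most $8$. An edge with no forbidden endpoint meets $\gamma$ in at most four points. Each component of its intersection with $\Omega(\gamma)$ is either the whole edge or contains one of these points. Hence
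\begin{equation}\label{eq:four}
\text{an edge with no forbidden endpoint meets $\Omega(\gamma)$ in at most four arcs.}
\end{equation}

Let $\Omega$ be the region of a pocket, or the whole plane; in the latter case no vertex is forbidden. A \emph{comb} in $\Omega$ consists of an arc called the \emph{spine}, a set $Y$ of $R$ vertices, and, for each $y\in Y$, an arc from $y$ to a crossing on the spine, called the \emph{tooth} of $y$. We require that
\begin{itemize}
\item the spine and the teeth lie in $\Omega$;
\item the host of each tooth has no forbidden endpoint, and shares no endpoint with the host of the spine;
\item $w$ is at most $\theta$ on the spine and at most $\theta+1$ on each tooth.
\end{itemize}
In particular, $w$ is at most $4\theta$ on the union of the spine and any two teeth.

\begin{lemma}\label{lem:comb}
The whole plane contains a comb, and so does the region of every pocket.
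\end{lemma}

\begin{proof}
Let $\Omega$ be the set in question. If it is the plane, take $\gamma$, $\sigma$, and $\pi$ to be empty. Let $\mathcal F$ be the family of $m$-sets whose cliques meet $\Omega$, and put $W=x(\mathcal F)$. Then $W\ge2w(\pi)+\theta$, by the definition of a pocket or, for the plane, by~\eqref{eq:heavy}. Call $A\in\mathcal F$ \emph{good} if it has no forbidden vertex and $K_A$ avoids $\pi$. The other members of $\mathcal F$ have total weight at most $8+w(\pi)\le W/2$.

For each good $A$ we choose an arc $\alpha_A\subseteq\Omega$ that starts at a vertex $v_A\in A$ and is hosted by an edge of $K_A$. If $K_A$ meets $\sigma$, then one of its edges crosses $\gamma$ exactly once. The winding numbers of $\gamma$ around the endpoints of this edge differ, so one endpoint lies in a bounded cell of $\gamma$. We let $\alpha_A$ run from that endpoint to $\sigma$. If $K_A$ does not meet $\sigma$, then it avoids $\gamma$ and hence lies in $\Omega$. In this case we let $\alpha_A$ be a heavy edge of $K_A$.

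Call a good set $A$ \emph{short} if $w(\alpha_A)<\theta$, and \emph{long} otherwise. For short $A$ put $\beta_A=\alpha_A$; this arc is not a heavy edge, so it ends on $\sigma$. For long $A$, let $\beta_A$ be the shortest initial arc of $\alpha_A$ with $w(\beta_A)\ge\theta$. Since loads are at most $1$, we have $w(\{v_A\})\le1$, and extending an arc to the next crossing or vertex increases $w$ by at most $1$. Thus $w(\beta_A)\le\theta+1$ in both cases.

\medskip
\noindent\textbf{Claim.} There is an arc $t\subseteq\Omega$ such that the good sets $A$ with $\beta_A\cap t\ne\emptyset$ have total weight
\[
s\ge\lambda\Bigl(1+\frac{w(t)}\Delta\Bigr),\qquad\text{where }\lambda=\frac{\theta}{64m^2}.
\]

\noindent\textbf{Proof of Claim.} If the short sets have total weight at least $W/4$, take $t=\sigma$. Then $s\ge W/4\ge\theta/8+w(\sigma)/8$, which suffices.

Otherwise the long sets have total weight at least $W/4$. Let $\mathcal F'$ consist of the members of $\mathcal F$ with no forbidden vertex. For $B\in\mathcal F'$, let $s(B)$ be the total weight of the long sets $A$ for which $\beta_A$ meets $K_B$. A set whose clique meets $\beta_A$ or $K_B\cap\Omega$ belongs to $\mathcal F$. Double counting and~\eqref{eq:sparse} therefore give, respectively,
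\[
\sum_{B\in\mathcal F'}x(B)\,s(B)\ge(\theta-8)\frac W4\ge\frac{\theta W}8,
\qquad
\sum_{B\in\mathcal F'}x(B)\Bigl(1+\frac{w(K_B\cap\Omega)}\Delta\Bigr)\le2W .
\]
So some $B\in\mathcal F'$ has $s(B)\ge\frac\theta{16}\bigl(1+w(K_B\cap\Omega)/\Delta\bigr)$. By~\eqref{eq:four}, $K_B\cap\Omega$ is a union of at most $4m^2$ arcs. One of them has $s\ge s(B)/(4m^2)$, and the claim follows.

\medskip
Let $g$ be the host of $t$. From the sets counted by $s$, discard those containing an endpoint of $g$, at a cost of at most $2$. For each remaining set $A$, cut $\beta_A$ at its first point on $t$, which is a crossing with $g$. Sets whose arcs end at the same crossing have an edge in common, so their total weight is at most $1$. Going along $t$, collect these crossings into consecutive groups, each carrying weight between $R$ and $R+1$, until less than $R$ is left. Since $s\ge\lambda\ge2(R+2)$, the number $k$ of groups satisfies
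\[
k\ge\frac{s-2-R}{R+1}\ge\frac s{4R}.
\]
The groups span pairwise disjoint arcs $t_1,\dots,t_k\subseteq t$. An $m$-clique containing no endpoint of $g$ meets $g$ in at most $m^2$ points. Hence $\sum_iw(t_i)\le2k+m^2w(t)$, and some $i$ satisfies
\[
w(t_i)\le2+\frac{4Rm^2w(t)}s\le2+\frac{4Rm^2\Delta}\lambda=2+25600Rm^6\le\theta .
\]
Take $t_i$ as the spine. Its group has weight at least $R$ and loads are at most $1$, so it provides $R$ distinct vertices $v_A$. Their shortened arcs $\beta_A$ are the teeth.
\end{proof}

A pocket is \emph{minimal} if its region does not properly contain the region of another pocket.

\begin{lemma}\label{lem:minimal}
Consider a comb with vertex set $Y$ in the region $\Omega$ of a minimal pocket $\gamma$. Let $\rho\subseteq\Omega$ be an arc that is hosted by an edge of $K_Y$ and has both ends on teeth. Then $w(\rho)<9\theta$.
\end{lemma}

\begin{proof}
Join the ends of $\rho$ by a curve $\pi'$ that follows a tooth, the spine, and a tooth. Then $w(\pi')\le4\theta$. If $w(\rho)\ge9\theta$, then $\rho$ and $\pi'$ form a pocket $\gamma'\subseteq\Omega$. The unbounded cell of $\gamma$ avoids $\gamma'$, so $\Omega(\gamma')\subseteq\Omega$. Equality holds by minimality, and hence $\partial\Omega\subseteq\gamma\cap\gamma'$.

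The hosts of $\rho$ and of the teeth are not hosts of $\gamma$. Thus the union of $\gamma\cap\gamma'$ and the spine consists of a simple arc and finitely many points, and its complement is connected. This complement avoids $\partial\Omega$. Yet it contains points outside $\Omega$, and it contains the vertices of $Y$, which lie in $\Omega$. This is a contradiction.
\end{proof}

A set $X$ of five vertices \emph{guards} a pocket if every point of the pocket is deep for $X$.

\begin{lemma}\label{lem:guard}
The region of every pocket contains five vertices that guard some pocket.
\end{lemma}

\begin{proof}
It is enough to consider the region $\Omega$ of a minimal pocket $\gamma$. Take a comb in $\Omega$ with vertex set $Y$, and apply Lemma~\ref{lem:dichotomy} to $Y$ and the hosts of $\gamma$. In case (a), \eqref{eq:heavy} gives a heavy edge of $K_Y$ that avoids $\gamma$ and so lies in $\Omega$. This contradicts Lemma~\ref{lem:minimal}. Hence we have sets $X$ and $Z$ as in (b).

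For $z\in Z$, follow the tooth of $z$ from $z$ to its first point $u_z$ on $K_X$ or on the spine. This point is a crossing. By~\eqref{eq:four}, the spine and $K_X\cap\Omega$ together consist of at most $1+4\binom{19}2=685$ arcs in $\Omega$. So there are $m$ vertices $z\in Z$ whose points $u_z$ lie on the same one of these arcs. They span a heavy edge $yz$. Let $\rho$ be the part of that arc between $u_y$ and $u_z$. We have $w(\rho)<9\theta$, either because $\rho$ is part of the spine or by Lemma~\ref{lem:minimal}. Let $\pi'$ run from $z$ to $u_z$ along a tooth, then along $\rho$, and then from $u_y$ to $y$ along a tooth. Then
\[
w(\pi')\le9\theta+2(\theta+1)\le12\theta .
\]
As $w(yz)>25\theta$, the edge $yz$ and the curve $\pi'$ form a pocket $\gamma'$.

To find a guard, delete from $X$ any endpoints of the host of $\rho$. This leaves a set $X_1$ of at least $17$ vertices. The two pieces of teeth in $\pi'$ avoid $K_{X_1}$. Before $u_y$ and $u_z$ this holds by the choice of these points, and each of $u_y,u_z$ lies only on the host of its tooth and the host of $\rho$. Since $y$ and $z$ are deep for $X_1$, so are $u_y$ and $u_z$.

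It follows that each of the arcs $yz$ and $\rho$ crosses every triangle of $X_1$ an even number of times. It also crosses every edge of $K_{X_1}$ at most once. A set of edges of a complete graph that has an even number of edges in every triangle is a cut, possibly empty. So each of the two arcs splits $X_1$ into two classes and crosses no edge within a class. Among $17$ vertices, there are five that lie in the same class for both arcs. Their clique avoids $\gamma'$. As $\gamma'$ is connected and contains the deep point $y$, these five vertices guard $\gamma'$. They belong to $Y\subseteq\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:light}]
We continue with the counterexample fixed above. By Lemma~\ref{lem:comb} the plane contains a comb. A heavy edge between two of its vertices, closed up through the comb, is a pocket. By Lemma~\ref{lem:guard}, some five vertices guard a pocket. Among all sets $X$ that guard a pocket, choose one for which the unbounded cell $D$ of $K_X$ is maximal under inclusion. Let $\gamma$ be a pocket guarded by $X$.

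The connected set $K_X$ avoids $\gamma$, so it lies in one cell of $\gamma$. Suppose that this cell is bounded. Then the closure of the unbounded cell of $\gamma$ is a connected unbounded set that avoids $K_X$ and contains a point of $\gamma$. That point would be shallow for $X$, but it is deep. Hence $K_X$ avoids $\Omega(\gamma)$. Since $\Omega(\gamma)$ is connected, all its points are deep for $X$.

By Lemma~\ref{lem:guard}, some set $X'$ of five vertices in $\Omega(\gamma)$ guards a pocket. These vertices are deep for $X$, so $K_{X'}$ avoids $\overline D$ by Lemma~\ref{lem:noreturn}. The unbounded cell of $K_{X'}$ therefore contains $\overline D$, which is strictly larger than $D$. This contradicts the choice of $X$.
\end{proof}

\section{The main result}\label{sec:main}

We now build a sparse weighting of large total weight. The tool is Brouwer's theorem: every continuous map from a closed cube to itself has a fixed point.

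\begin{proposition}\label{prop:weighting}
Let $n\ge m\ge2$ and $\Delta=m^{C_0}$. Every separate-simple complete graph drawing on $n$ vertices has a $\Delta$-sparse weighting in which at least $n-m+1$ vertices have load exactly $1$.
\end{proposition}

\begin{proof}
Let $V$ be the vertex set and put $T=n+1$. For a vector $\tau\in[0,T]^V$ of \emph{release times}, we define weightings $x_0,x_1,\dots,x_T$, starting with $x_0=0$. Write $w_j$ for the function $w$ associated with $x_j$. In round $j=1,\dots,T$, put
\begin{align*}
a_j(v)&=\min\bigl\{1,\max\{0,\,j-\tau_v\}\bigr\},\\
s_j(A)&=\max\Bigl\{0,\ \frac\Delta4+1-w_{j-1}(K_A)\Bigr\}\prod_{v\in A}a_j(v),\\
y_j(A)&=\frac{s_j(A)}{\max\bigl\{1,\sum_Bs_j(B)\bigr\}},
\end{align*}
and $x_j=x_{j-1}+y_j$. Thus each round adds total weight at most $1$, on sets of released vertices whose cliques meet little of the earlier weight. All these quantities are continuous in $\tau$.

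Let $\ell_v(\tau)$ be the load of $v$ in $x_T$. By Brouwer's theorem there is a vector $\tau$ with
\[
\tau_v=\min\bigl\{T,\max\{0,\ \tau_v+\ell_v(\tau)-1\}\bigr\}\qquad\text{for all }v\in V .
\]
Fix such a $\tau$. If $\tau_v=T$, then $a_j(v)=0$ in every round, so $\ell_v=0$ and the right-hand side equals $T-1$. Hence $\tau_v<T$ for all $v$. The equation now shows that $\ell_v\le1$ for every $v$, and that $\ell_v=1$ whenever $\tau_v>0$.

Next we check that each $x_k$ is $\Delta$-sparse. Its loads are at most those of $x_T$, so at most $1$. Substitute $x_k=y_1+\dots+y_k$ into the left-hand side of~\eqref{eq:sparse}, and sort the terms by the later of their two rounds. If $y_j(A)>0$, then $w_{j-1}(K_A)\le\Delta/4+1$. Also $y_j$ has total weight at most $1$. The left-hand side is therefore at most
\[
\sum_{j=1}^k\sum_{A\in\mathcal F}y_j(A)\bigl(2w_{j-1}(K_A)+1\bigr)\le\Bigl(\frac\Delta2+3\Bigr)x_k(\mathcal F)\le\Delta\,x_k(\mathcal F).
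\]

It remains to show that fewer than $m$ vertices have $\tau_v=0$. Suppose otherwise. Then, for every round $j$, the set $S_j=\{v:\tau_v\le j-1\}$ has at least $m$ vertices. Every set of positive weight in $x_{j-1}$ is contained in $S_j$. Apply Proposition~\ref{prop:light} to the weighting $x_{j-1}$ on the sub-drawing induced by $S_j$. It gives an $m$-set $A\subseteq S_j$ with $w_{j-1}(K_A)\le\Delta/4$. Since $a_j=1$ on $S_j$, we get $s_j(A)\ge1$, so round $j$ adds total weight exactly $1$. Thus $x_T$ has total weight $n+1$. This is impossible, because its loads sum to at most $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the weighting $x$ of Proposition~\ref{prop:weighting}. Summing the loads shows that its total weight $W$ satisfies $W\ge(n-m+1)/m\ge n/m^2$.

We finish with the random ordering argument behind the Caro--Wei bound; see~\cite{AS}. Give each set $A$ with $x(A)>0$ an independent exponential random variable of rate $x(A)$. Keep $A$ if its variable is the smallest among those of the sets $B$ with $K_B\cap K_A\ne\emptyset$. The cliques of the kept sets are pairwise disjoint, and $A$ is kept with probability $x(A)/w(K_A)$. By the Cauchy--Schwarz inequality and~\eqref{eq:sparse}, the expected number of kept sets is
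\[
\sum_{A:\,x(A)>0}\frac{x(A)}{w(K_A)}\ge\frac{W^2}{\sum_Ax(A)\,w(K_A)}\ge\frac W\Delta\ge\frac n{m^{C_0+2}} .
\]
The theorem follows with $C=C_0+2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:separate}]
The first statement is the case $m=2$ of Theorem~\ref{thm:main}. In particular, $2^CN$ vertices force $N$ pairwise disjoint edges. These contain a plane sub-drawing of every $N$-vertex graph of maximum degree at most one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
Only finitely many graphs have at most $k$ vertices. So there is an $m=m(k)\ge2$ such that every simple complete graph drawing on $m$ vertices has a plane sub-drawing of each guaranteed structure on at most $k$ vertices. This includes every component of $G$. Put $C_k=m^C$. Theorem~\ref{thm:main} gives $N$ pairwise disjoint $m$-cliques, and we place the components of $G$ in different cliques.
\end{proof}

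\section{Discussion}\label{sec:discussion}

The exponent $C$ comes from Ramsey numbers and is very large. In a straight-line drawing, parallel lines split the vertices into $\lfloor n/m\rfloor$ disjoint $m$-cliques. Intervals of the vertex order do the same in the convex and twisted drawings of~\cite{PST}. Does every separate-simple complete graph drawing contain $\Omega(n/m)$ disjoint $m$-cliques? Theorem~\ref{thm:main} gives polynomially many disjoint cliques of polynomial size, but it does not give two of linear size.

Our method does not settle the other rule of Weinberger and Zeng. Adjacent-simple complete graph drawings need not contain two disjoint triangles~\cite[Theorem~2]{WZ}, so for them Theorem~\ref{thm:main} fails whenever $m\ge3$. We do not know whether it holds for $m=2$. A proof would need a substitute for Proposition~\ref{prop:light}, which is false in that setting. To see this, take a Type~II drawing on $n$ vertices~\cite[Proposition~6]{WZ}, in which two edges are disjoint only if their endpoints alternate in the vertex order. Giving every edge weight $1/(n-1)$ yields a $\Delta$-sparse weighting with $\Delta=n/2$. Each edge $e$ is disjoint from at most $(n-2)^2/4$ others, so $w(e)>\Delta/2$. This drawing still has $\lfloor n/2\rfloor$ disjoint edges, so a linear bound for all adjacent-simple complete graph drawings remains possible.

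\end{document}
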